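\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thmIntro}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Tor}{\operatorname{Tor}}

\title{Tarski's problem for locally free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every non abelian locally free group with cyclic centralizers has the same first order theory as a non abelian free group.
\end{abstract}

\section{Introduction}

Sela \cite{Sel6} and Kharlampovich and Myasnikov \cite{KM06} answered Tarski's question by proving that all non abelian free groups have the same first order theory. The models of this theory are called elementarily free groups. The theory is stable \cite{Sel8}, and Perin and Sklinos \cite{PS16,PS18} studied its forking relation by means of JSJ decompositions. They work in free groups of finite rank, and they single out as the main obstacle how little is known about saturated models.

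In fact, little is known about any model which is not finitely generated. The finitely generated ones are the hyperbolic towers (see \cite{GLS} for the precise statement). The standard ways of producing further models are ultrapowers, free products \cite{Sel10}, and unions of elementary chains, such as the universal model of \cite{GLS}. In the opposite direction, Kharlampovich and Natoli \cite{KN} showed that a countable model whose abelian subgroups are cyclic is the union of a chain of towers.

The inclusions in such a chain need not be elementary, and the difficulty is to decide when the union is a model. It always satisfies the $\forall\exists$ sentences which are true in free groups, but it can fail other sentences, even if all the terms are free. For instance, the locally free group $\Z[1/2]*\Z$ has a non trivial centralizer in which every element is a square.

The aim of this paper is to show that, for unions of free groups, infinitely many roots are the only possible source of trouble. We say that a group has \textbf{cyclic centralizers} if the centralizer of each non trivial element is cyclic. Our main result is:

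\begin{thmIntro}\label{Main}
Every non abelian locally free group with cyclic centralizers is elementarily free.
\end{thmIntro}

There is no assumption on cardinality. The following examples show what kind of groups are covered.

\begin{example}
Let $f:F_2\to F_2$ be an injective endomorphism whose image is malnormal and lies in $[F_2,F_2]$. Let $H$ be the direct limit of $F_2\to F_2\to\cdots$ along $f$. By malnormality $H$ has cyclic centralizers, so it is elementarily free. Yet $H$ is perfect, so no non trivial finitely generated subgroup of $H$ is elementary: a basis element of such a subgroup is a product of commutators in $H$, but not in the subgroup.
\end{example}

\begin{example}
The theorem applies to all non abelian locally free subgroups of torsion-free hyperbolic groups. It also applies to all non abelian subgroups of an inverse limit of free groups. Indeed, by the Hopf property a finitely generated subgroup of such a limit embeds in one of the terms, and so does a locally cyclic subgroup. In particular, the fundamental group of the Hawaiian earring is elementarily free, as is the fundamental group of any subset of the plane, provided it is non abelian (see \cite{FZ} for the embedding).
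\end{example}

Theorem \ref{Main} follows from a local statement. To our knowledge this statement is new even for free groups, where it says that a first order property of a tuple is decided in a subgroup of bounded rank.

\begin{thmIntro}\label{Local}
For every formula $\phi(y)$ and every $n$ there is an integer $\rho$ with the following property. Let $H$ be a non abelian locally free group with cyclic centralizers, and let $K\le H$ have rank at most $n$. Then $K$ lies in a non abelian subgroup $K'$ of rank at most $\rho$ such that
$$L\models\phi(y)\iff H\models\phi(y)$$
for every tuple $y$ in $K$ and every finitely generated $L$ with $K'\le L\le H$.
\end{thmIntro}

A finitely generated free group $P$ is an \textbf{algebraic extension} of a subgroup $K$ if no proper free factor of $P$ contains $K$ (see \cite{MVW}). The next result extends the theorem that non abelian free factors are elementary.

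\begin{thmIntro}\label{Embedding}
Let $H'$ be locally free with cyclic centralizers, and let $H\le H'$ be non abelian. Suppose that $H$ contains every algebraic extension in $H'$ of each of its finitely generated subgroups. Then $H$ is an elementary subgroup of $H'$.
\end{thmIntro}

The heart of the paper is a group theoretic finiteness theorem. Call a solution of a system of equations isolated if it does not come from a solution with a free parameter (see Definition \ref{Isolated}).

\begin{thmIntro}\label{Finiteness}
Let $B$ be a finitely presented group with a distinguished tuple $y$. Let $H$ be locally free with cyclic centralizers, and let $K\le H$ be finitely generated. Then the images of all isolated morphisms $b:B\to H$ with $b(y)$ in $K$ lie in one finitely generated subgroup of $H$. Its rank can be bounded in terms of $B$ and $\rk K$.
\end{thmIntro}

We do not classify all elementarily free groups. In particular, we leave open whether a non abelian locally free group is elementarily free as soon as no centralizer of a non trivial element is $p$-divisible for any prime $p$.

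\paragraph{Outline of the proof.}
Sela's quantifier elimination, which we use as a black box, shows that a formula satisfiable in a free group has a solution built from isolated morphisms, roots and a non commuting pair (Section \ref{Towers}). By Theorem \ref{Finiteness}, all these ingredients lie in one finitely generated subgroup of $H$. Theorems \ref{Main}, \ref{Local} and \ref{Embedding} then follow by induction on formulas (Section \ref{Elementarity}).

Theorem \ref{Finiteness} is proved in two steps. In Section \ref{Rank} we show that the algebraic extensions of bounded rank of a given subgroup all fit in a subgroup of bounded rank. This rests on Jaikin-Zapirain's closure theorem \cite{JZ}. A counterexample to Theorem \ref{Finiteness} thus gives an infinite chain of free groups of constant rank, with a new solution at each level.

In Section \ref{Chains} we rule out such chains. Each solution identifies boundedly many pairs of paths in a Stallings graph. If these paths miss an edge, Makanin's elimination process reduces the problem to a simpler graph. If they cover the graph, one long word is read along many different paths. This forces periodicity and produces roots of unbounded order.

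\section{Towers}\label{Towers}

All formulas are in the language of groups, without parameters.

\begin{definition}\label{Isolated}
Let $B$ be a finitely presented group with a distinguished tuple $y$, and let $H$ be locally free. A morphism $b:B\to H$ is \textbf{isolated} if it has no factorization
$$B\twoheadrightarrow A*\Phi\to H$$
in which $\Phi$ is a non trivial free group, $y$ is sent into $A$, and $A\to H$ is injective.
\end{definition}

This depends only on the map $B\to b(B)$, and not on $H$. The image of an isolated morphism is an algebraic extension of $\langle b(y)\rangle$. If $B=\langle x,y\mid [x,y]\rangle$, then every $b$ with $b(y)\ne1$ is isolated, so taking a root is a special case.

A \textbf{tower} over $B$ is a chain $B=G_0\le\dots\le G_m=G$ in which each $G_{i+1}$ is obtained from $G_i$ in one of three ways:
\begin{enumerate}
\item[(i)] $G_{i+1}=G_i*\langle t\rangle$;
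\item[(ii)] $G_{i+1}=G_i*_C(C\times\langle t\rangle)$, where $C$ is the centralizer of some $c\ne1$;
\item[(iii)] a compact surface is glued to $G_i$ along its (possibly empty) boundary, and there is a retraction $r:G_{i+1}\to G_i$ under which the surface group has non abelian image.
\end{enumerate}

Let $F$ be a non abelian free group. A \textbf{test sequence} over $b:B\to F$ is a sequence of extensions $h_n:G\to F$ of $b$, built floor by floor as follows.
\begin{itemize}
\item In case (i), $h_n(t)$ is a small cancellation word.
\item In case (ii), $h_n(t)$ is a power of the root of $h_n(c)$.
\item In case (iii), $h_n=h_n|_{G_i}\circ r\circ\tau_n$, where $\tau_n$ is an automorphism fixing $G_i$ and induced by a homeomorphism of the surface.
\end{itemize}
The choices are subject to the growth conditions of \cite[Definition 1.20]{Sel2}. We only need to know that these are met by any sufficiently long words with sufficiently small pieces, sufficiently large exponents, and suitable $\tau_n$.

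\begin{theorem}[Sela]\label{Sela}
For every formula $\phi(x,y)$ there are finitely many towers $G^j$ over finitely presented groups $B^j$, with tuples $y$ in $B^j$ and $x$ in $G^j$, such that the following holds.

Let $F$ be a non abelian free group of finite rank, and suppose $F\models\exists x\,\phi(x,y_0)$. Then there are an index $j$, an isolated morphism $b:B^j\to F$ with $b(y)=y_0$, and a residue class for each floor of type (ii), such that:
\begin{enumerate}
\item test sequences over $b$ exist;
\item every test sequence over $b$ whose exponents lie in these classes satisfies $F\models\phi(h_n(x),y_0)$ for all large $n$.
\end{enumerate}
\end{theorem}

This is the output of Sela's quantifier elimination. He does not state it in one place, so we indicate where its parts are found.
\begin{itemize}
\item The towers form the graded Diophantine envelope of $\phi$ \cite[Theorem 1.5]{Sel9}. For a formula without parameters the construction does not depend on the rank of $F$ \cite{Sel6}.
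\item The morphism $b$ is rigid or strictly solid. By definition it does not factor through a flexible quotient, and in particular not through a free product as in Definition \ref{Isolated} \cite[Section 10]{Sel1}.
\item Whether a test sequence satisfies $\phi$ is governed by finitely many closures of the tower, that is, by congruence conditions on its exponents. See \cite[Section 1]{Sel5} and \cite[Theorems 39 and 40]{Sel6}, restated in \cite[Theorem 1.6]{Sel9}, as well as the account in \cite{BS}.
\end{itemize}

Fix a finite family of pairs $(B,y)$. For $K\le H$, let $K^{(1)}$ be the subgroup generated by $K$ and the images of all isolated morphisms $b:B\to H$ with $B$ in the family and $b(y)$ in $K$. Put $K^{(m+1)}=(K^{(m)})^{(1)}$.

\begin{proposition}\label{Witness}
For every formula $\phi(x,y)$ there are a finite family and an integer $m$ with the following property. Let $K$ be a non abelian subgroup of a free group $F$ of finite rank, let $y_0$ be a tuple in $K$, and suppose $F\models\exists x\,\phi(x,y_0)$. Then $F\models\phi(x_0,y_0)$ for some tuple $x_0$ in $K^{(m)}$.
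\end{proposition}

\begin{proof}
The family consists of the groups $B^j$ and of $\langle x,y\mid[x,y]\rangle$. Take $m$ larger than the number of floors of each tower. Let $b$ be given by Theorem \ref{Sela}, so that its image lies in $K^{(1)}$.

We build a test sequence with $h_n(G_i)\le K^{(i+1)}$ for all $i$. For a floor of type (i) we use words in $K$: if $u,v\in K$ do not commute, the words $\prod_{l=1}^N u^{k+l}v$ are as long, and have pieces as small, as we wish. For a floor of type (ii), the root of $h_n(c)$ lies in $K^{(i+2)}$, and we take the exponent in the prescribed class. A floor of type (iii) does not enlarge the image. Now let $x_0=h_n(x)$ for $n$ large.
\end{proof}

\section{Graphs}\label{Graphs}

Fix a basis of a free group $F$. Graphs are finite and possibly disconnected. Their edges are labelled by basis elements, and maps preserve labels. A graph is \textbf{folded} if a path in it is determined by its origin and its label. In a folded graph, two paths with the same label which are at the same vertex at some time are equal.

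The \textbf{core} of a graph is its largest subgraph without vertices of valence at most one. A core graph is a union of \textbf{topological edges}, that is, of maximal paths whose interior vertices have valence two. Its \textbf{complexity} $\kappa$ is the sum of $2\rk\pi_1(C)-1$ over its components $C$. It has at most $2\kappa$ topological edges, and a proper core subgraph has strictly smaller complexity. We write $|\Delta|$ for the number of edges of $\Delta$.

We denote by $\Delta_Z$ the Stallings graph of a finitely generated subgroup $Z$ \cite{Sta}. If $Z\ne1$, we may conjugate the basis so that some non trivial element of $Z$ is cyclically reduced. Then $\Delta_Z$ is a core graph, and so is $\Delta_{Z'}$ for every finitely generated $Z'\ge Z$.

We use the following consequence of Kurosh's theorem: if $P$ is an algebraic extension of $Y$ and $Y\le Z$, then $\langle Z,P\rangle$ is an algebraic extension of $Z$.

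\subsection{Absorbing identifications}

The next definition expresses that some identifications can be achieved by adding free generators.

\begin{definition}
Let $u:\Delta\to\Delta'$ and $q:\Delta\to\Theta$ be maps of graphs. We say that $\Delta'$ \textbf{absorbs} $q$ if there are
\begin{itemize}
\item a graph $\Delta''\supseteq\Delta'$, whose new edges may be labelled by arbitrary elements of $F$;
\item a map $\sigma$ sending the vertices of $\Theta$ to vertices of $\Delta''$, and each edge to a path with the corresponding endpoints and the same label in $F$;
\item for each vertex $v$ of $\Delta$, a path $\pi_v$ from $\sigma q(v)$ to $u(v)$ whose label is trivial in $F$,
\end{itemize}
such that for each edge $e$ of $\Delta$ from $v$ to $w$ we have
\begin{equation}\label{Natural}
\sigma q(e)\simeq\pi_v\,u(e)\,\pi_w^{-1}.
\end{equation}
If $\sim$ is an equivalence relation on the edges of $\Delta$ which respects labels, we say that $\Delta'$ absorbs $\sim$ if it absorbs $\Delta\to\Delta/\!\sim$.
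\end{definition}

Suppose that $\Delta$ and $\Theta$ are connected, that $\Delta'=\Delta_Z$, and that the maps are based. Absorption then gives a morphism
\begin{equation}\label{Lift}
\pi_1(\Theta)\to Z*\Phi,\qquad \Phi\text{ free}.
\end{equation}
It lifts the label morphism $\pi_1(\Theta)\to F$, and it agrees with $u$ on loops coming from $\Delta$.

Two remarks are immediate. If a subgraph of $\Delta'$ containing $u(\Delta)$ absorbs $\sim$, so does $\Delta'$. If $u$ factors through a graph $\Delta_1$ and $\Delta'$ absorbs the relation generated on $\Delta_1$ by the image of $\sim$, then $\Delta'$ absorbs $\sim$.

\begin{lemma}\label{Peel}
Let $u:\Delta\to\Delta'$ and $\sim$ be as above.
\begin{enumerate}
\item If $\Delta'$ absorbs $\sim$, it absorbs every map $q:\Delta\to\Theta$ which induces $\sim$ on edges.
\item Let $U\subseteq\Delta$ be a subgraph containing every edge which is equivalent to another edge, and let $A$ be the core of $U$. If $\Delta'$ absorbs the restriction of $\sim$ to $A$, then it absorbs $\sim$.
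\end{enumerate}
\end{lemma}

\begin{proof}
1. The graph $\Theta$ is obtained from $\Delta/\!\sim$ by identifying vertices and by adding vertices and edges. To identify $w$ with $w'$, add to $\Delta''$ an edge with trivial label from $\sigma(w)$ to $\sigma(w')$. Then move $\sigma(w')$ along this edge, adjusting $\sigma$ on the adjacent edges and the relevant paths $\pi_v$. To add a vertex or an edge, add one with the same label to $\Delta''$.

2. We may assume that $U$ contains all the vertices of $\Delta$. Let $q:\Delta\to\Delta/\!\sim$ be the quotient map. By the first part, $\Delta'$ absorbs $A\to q(U)$. This defines $\sigma$ on $q(U)$, and $\pi_v$ for $v$ in $A$.

In each component of $U$ which is a tree, choose a vertex $v$ and let $\pi_v$ be a new edge with trivial label. The remaining vertices of $U$ lie on trees attached to the vertices treated so far. Moving outwards along these trees, we use (\ref{Natural}) to define $\pi_w$ from $\pi_v$. Finally, an edge $e$ outside $U$ is equivalent to no other edge, so we can use (\ref{Natural}) to define $\sigma q(e)$.
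\end{proof}

\subsection{Bands}

A \textbf{band} on $\Delta$ is a pair of non trivial reduced paths with the same reduced label. A set of bands generates an equivalence relation on edges, by matching the two paths of each band edge by edge. We say that the set is absorbed when this relation is. A band is \textbf{trivial in} $\Delta'$ if its two paths have the same image in $\Delta'$.

The following is a form of Makanin's elimination process \cite{Mak} (compare the cut equations of \cite{KM05}).

\begin{lemma}\label{Eliminate}
Let $\Delta$ be obtained from a subgraph $A$ by adding arcs with disjoint interiors and reduced labels. Consider $s$ bands on $\Delta$, each of whose paths lies either in $A$ or in one of the arcs. Then the relation they induce on the edges of $A$ is generated by at most $s$ bands on $A$.
\end{lemma}

\begin{proof}
Form a disjoint union of segments, consisting of the arcs and of a separate copy of each path which lies in $A$. Let $S$ be the union of these copies. The bands lift to this union of segments. It suffices to generate the relation induced on $S$ by at most $s$ bands on $S$, and to map these back to $A$.

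We remove the edges outside $S$ one at a time, discarding empty bands and bands of the form $(p,p)$ whenever they appear. Let $e$ be an end edge of a segment outside $S$. If no band contains $e$, delete it.

Otherwise choose a band $(p,p')$ with $e$ in $p$ and $p$ as long as possible. The path $p'$ does not contain $e$: otherwise $p'=p^{\pm1}$, and a non trivial reduced word differs from its inverse. Every other path containing $e$ lies in $p$, and we replace it by the corresponding subpath of $p'$. This does not change the relation.

Now $e$ occurs only in $p$. Shorten $(p,p')$ by removing $e$ and its partner, and delete $e$. The relation on the remaining edges is unchanged, and the number of bands has not increased.
\end{proof}

\subsection{Repeated words}

We write $v\cdot z$ for the endpoint of the path from $v$ with label $z$.

\begin{lemma}\label{Periodic}
Let $\Delta$ be a folded core graph with at most $t$ topological edges. Let $W$ be a reduced word with $|W|\ge|\Delta|/C$, where $C$ is a positive integer. The paths labelled $W$ can be partitioned into at most $18Ct$ classes, so that each class with more than one element has the following form, after possibly reversing all its paths.

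There are a vertex $v$, a word $z$, an integer $k\ge1$, and a path $\gamma$ from $v$ with reduced label $z^{2k}$ which lies in one topological edge. At some common time, the paths of the class are at distinct vertices $v\cdot z^l$ with $0\le l\le k$, including $l=0$ and $l=k$. The path which is at $v$ goes on to traverse $\gamma$.
\end{lemma}

\begin{proof}
Look at the paths at time $\lfloor|W|/2\rfloor$, when they are at distinct vertices. Each of the at most $2t$ paths which is at an endpoint of a topological edge forms a class by itself. Divide each topological edge into $8C$ equal real intervals, and classify the other paths by their interval and direction of travel.

Consider a class with at least two elements, in a topological edge $E$. After reversing if necessary, its interval lies in the first half of $E$ for the direction of travel. Let $v$ be the rearmost position, and let $L$ be the distance from $v$ to the foremost one. Then $1\le L\le|E|/8C\le|W|/8$. Hence at least $2L$ edges of $E$ lie ahead of $v$, and at least $2L$ letters of $W$ remain to be read.

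Let $\gamma$ consist of the $2L$ edges following $v$. The path at $v$ reads the label of $\gamma$. A path at distance $d\le L$ ahead of $v$ reads the same letters, so this label has period $d$. By the theorem of Fine and Wilf \cite{FW}, the greatest common divisor of these distances is also a period. Let $z$ be the prefix of that length.
\end{proof}

A \textbf{$z$-cycle of length $k$} in a folded graph is a sequence $v, v\cdot z,\dots,v\cdot z^k=v$ whose first $k$ terms are distinct.

\begin{lemma}\label{Roots}
Let $H$ be locally free with cyclic centralizers, and let $Z\le H$ be finitely generated. There is an integer $M$ such that, if $h\in H$ has a non trivial power in $Z$, then $h^k\in Z$ for some $1\le k\le M$.
\end{lemma}

\begin{proof}
Consider the maximal cyclic subgroups $C$ of $H$ which meet $Z$ non trivially. Each index $[C:C\cap Z]$ is finite. Put $t=4\rk Z$. It suffices to show that the index exceeds $18t(2t+1)$ for at most $t$ such subgroups, up to conjugation by $Z$.

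Any finitely many of them lie, together with $Z$, in a finitely generated free group $F\le H$. Each of them corresponds to a $z_0$-cycle in $\Delta_Z$, where $z_0$ is cyclically reduced and not a proper power, and the length of the cycle is the index. Subgroups which are not conjugate by $Z$ give different closed paths.

Suppose the length exceeds $18t(2t+1)$. Read a long power of $z_0$ from each vertex of the cycle, and apply Lemma \ref{Periodic} with $C=1$. Some class has more than $2t+1$ elements. We continue its paths for ever around the cycle, and claim that they read $z^\infty$ from the common time on.

If not, they all leave the pattern $z^\infty$ after the same number of steps. Each path other than the foremost then leaves a trajectory along which the foremost has already gone further. It must do so at a vertex of valence at least three. These vertices are distinct, but there are at most $2t$ such vertices. This proves the claim.

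Hence $z$ is a power of a cyclic permutation of $z_0^{\pm1}$. So the cycle traverses a topological edge $E$ whose label is a subword of $z_0^{\pm\infty}$ of length at least $2|z_0|$. By Fine and Wilf, the least period of this label is $|z_0|$. Thus $E$ determines the closed path, and there are at most $t$ choices for $E$.
\end{proof}

\section{Bounding the rank}\label{Rank}

In this section $F$ is a free group of finite rank. Takahasi \cite{Tak} proved that a finitely generated subgroup of $F$ has only finitely many algebraic extensions in $F$. We need a statement which is uniform in $F$.

\begin{proposition}\label{Uniform}
Let $Y\le F$ have rank at most $n$. The algebraic extensions of $Y$ in $F$ of rank at most $r$ all lie in one subgroup of rank at most $n(2r+1)^r$.
\end{proposition}

\subsection{Closed subgroups}

Let $R=\Q F$, with augmentation $\varepsilon$ and augmentation ideal $I$. For $Z\le F$, let $I_Z$ be the left ideal generated by the elements $z-1$ with $z\in Z$. It is free of rank $\rk Z$, and $R/I_Z=\Q[F/Z]$.

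\begin{fact}[\cite{Coh,Lew,BD}]
The ring $R$ has global dimension at most one and has a universal field of fractions $D$. This skew field embeds over $R$ in the Malcev--Neumann series field $\Q((F))$, and $\Tor_1^R(D,D)=0$.
\end{fact}

Call an $R$-module \textbf{torsion-free} if it embeds in a $D$-vector space. By the fact above, $\Tor_1^R(D,M)=0$ for such a module $M$.

Moreover, if $M$ is torsion-free and $M'$ is any module, then $M\otimes_\Q M'$ with the diagonal action is torsion-free. Indeed, it suffices to treat $M=\Q((F))$. The map
$$\Big(\sum a_g g\Big)\otimes m\longmapsto\sum g\otimes a_g g^{-1}m$$
is injective. It takes values in the series with well ordered support and coefficients in $M'$, which form a $\Q((F))$-vector space. It carries the diagonal action to left multiplication.

Put $\Omega=D\otimes_R I$, and for $g\in F$ put $dg=1\otimes(g-1)$. For a finitely generated subgroup $Z$, let $V(Z)$ be the span of $dZ$ in $\Omega$. It is spanned by the images of any generating set of $Z$. Define
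$$\cl(Z)=\{g\in F: dg\in V(Z)\}.$$

The next lemma is due to Jaikin-Zapirain \cite{JZ}. We need the statement about modules, so we include a proof, based on the ideas of that paper.

\begin{lemma}\label{Closure}
The set $L=\cl(Z)$ is a subgroup of rank $\dim V(Z)$, and the natural map $I/I_L\to\Omega/V(Z)$ is injective.
\end{lemma}

\begin{proof}
Let $N$ be the kernel of $I\to\Omega/V(Z)$. Then $I/N$ is torsion-free, so the sequence
$$0\to N/I_Z\to I/I_Z\to I/N\to0$$
stays exact after tensoring with $D$. The last two terms both become $\Omega/V(Z)$. Hence $D\otimes_R(N/I_Z)=0$, and every morphism from $N/I_Z$ to a torsion-free module is zero.

Write $\bar g$ for the class of $g$ in $R/N$. Consider the morphism $\psi:R\to R/N\otimes_\Q R/N$ given by $g\mapsto\bar g\otimes\bar g$. It kills $I_Z$. It maps $N$ into the common kernel of $\varepsilon\otimes\mathrm{id}$ and $\mathrm{id}\otimes\varepsilon$, which is the torsion-free module $I/N\otimes_\Q I/N$. So $\psi(N)=0$.

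Thus $\bar g\mapsto\bar g\otimes\bar g$ extends to a linear map on $R/N$. By Dedekind's argument, the distinct elements $\bar g$ are then linearly independent. The stabilizer of $\bar1$ in $F$ is $L$, so $R/N=\Q[F/L]$ and $N=I_L$.

Finally, $\Tor_1^R(D,I/N)=0$ shows that $D\otimes_R I_L$ embeds in $\Omega$, with image $V(Z)$. Hence $\rk L=\dim V(Z)$.
\end{proof}

\subsection{Independent extensions}

The following lemma is in the spirit of Shenitzer's theorem on amalgams which are free \cite{She}.

\begin{lemma}\label{Independent}
Suppose $Z=\cl(Z)$. Let $Q_1,\dots,Q_m\le F$ be proper algebraic extensions of $Z$ such that the subspaces $V(Q_i)/V(Z)$ are independent. Then $m\le2\rk Z$.
\end{lemma}

\begin{proof}
We may assume $Z\ne1$. Consider the bipartite graph with vertex set $F/Z\sqcup\bigsqcup_iF/Q_i$, in which $gZ$ is joined to each $gQ_i$. We claim that it is a forest.

An embedded cycle would give a relation $\sum f_i=0$ in $\Q[F/Z]$. Here $f_i$ is the sum of the differences $x-x'$ over the passages $x',gQ_i,x$ of the cycle. Distinct cosets of $Q_i$ are disjoint, so some $f_i$ is not zero. But $f_i\in I_{Q_i}/I_Z$, which by Lemma \ref{Closure} embeds in $V(Q_i)/V(Z)$. This contradicts independence and proves the claim. By inversion, the claim also holds for right cosets.

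Write $e\sim_ie'$ if the edges $e,e'$ of $\Delta_Z$ have the same image in $\Delta_{Q_i}$. Let $\mathcal E$ be a non empty set of edges with a common label, and let $c_i$ be its number of $\sim_i$-classes. Identifying each edge with its origin, which is a coset of $Z$, the claim gives
$$\sum_i(|\mathcal E|-c_i)<|\mathcal E|.$$
At most $2(|\mathcal E|-c_i)$ elements of $\mathcal E$ are not alone in their $\sim_i$-class. By averaging, every subgraph of $\Delta_Z$ with at least one edge contains an edge which, for all but at most one $i$, is $\sim_i$-equivalent to no other edge of this subgraph.

Start from $\Delta_Z$, remove such an edge, pass to the core, and repeat. The complexity drops each time, so we reach the empty graph in fewer than $2\rk Z$ steps. If $m>2\rk Z$, some index $i$ is never exceptional. Applying Lemma \ref{Peel} at each step, from the last to the first, we see that $\Delta_Z$ absorbs the map $\Delta_Z\to\Delta_{Q_i}$.

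By (\ref{Lift}), $Q_i$ embeds in $Z*\Phi$ over $Z$. So $Z$ is a free factor of $Q_i$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Uniform}]
For a subgroup $Z=\cl(Z)$ containing $Y$, let $e(Z)\le r$ be the largest dimension of $(V(Z)+V(P))/V(Z)$, where $P$ runs over the extensions under consideration. If $e(Z)=0$, then $Z$ contains them all.

If $e(Z)>0$, choose $P_1,P_2,\dots$ for as long as possible so that each $P_i$ increases the dimension of $V(Z)+V(P_1)+\dots+V(P_{i-1})$ by $e(Z)$. The groups $Q_i=\langle Z,P_i\rangle$ satisfy the hypotheses of Lemma \ref{Independent}, so there are at most $2\rk Z$ of them. Therefore $Z'=\cl(\langle Z,P_1,P_2,\dots\rangle)$ satisfies
$$\rk Z'\le(2r+1)\rk Z\qquad\text{and}\qquad e(Z')<e(Z).$$
Starting from $\cl(Y)$, we finish in at most $r$ steps.
\end{proof}

\section{Proving finiteness}\label{Chains}

\subsection{Configurations}

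We will study an infinite chain of subgroups through Stallings graphs taken in larger and larger free groups. So from now on all graphs and bands depend on an integer $n$, which we omit from the notation.

Fix a non principal ultrafilter on the set of these integers. A statement involving finitely many of our objects is understood to hold for almost all $n$. Note that a choice among boundedly many numbered options can be taken to be independent of $n$.

\begin{definition}
A \textbf{configuration} of complexity at most $c$ consists of maps of folded core graphs
$$\Delta_0\to\Delta_1\to\Delta_2\to\cdots$$
with $\kappa(\Delta_j)\le c$, and of sets $\cB_1,\cB_2,\dots$ of bands on $\Delta_0$, whose size is bounded independently of the index and of $n$, such that:
\begin{enumerate}
\item[(a)] the bands of $\cB_i$ are trivial in $\Delta_i$;
\item[(b)] if $j<i$, then $\Delta_j$ does not absorb $\cB_i$;
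\item[(c)] for each $j$ there is $M_j$, independent of $n$, which bounds the length of every $z$-cycle in $\Delta_j$, for every word $z$.
\end{enumerate}
\end{definition}

Given indices $j_0<j_1<\cdots$, the graphs $\Delta_{j_i}$ and the images of the sets $\cB_{j_i}$ in $\Delta_{j_0}$ form a new configuration. We call this passing to a subsequence.

\begin{proposition}\label{NoConfiguration}
There is no configuration.
\end{proposition}

\begin{proof}
We argue by induction on $c$. If $c=0$, the graphs are empty and (b) fails. So let $c>0$, and let $s$ bound the size of the sets $\cB_i$.

Number the bands of each $\cB_i$. Colour a pair $j<i$ by the set of numbers of those bands of $\cB_i$ which are trivial in $\Delta_j$. By Ramsey's theorem, we may pass to a subsequence on which the colour is constant. We then discard the bands which are trivial in $\Delta_0$, which does not change the relations generated. Now
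\begin{equation}\label{New}
\text{for $j<i$, no band of $\cB_i$ is trivial in $\Delta_j$.}
\end{equation}
Let $U_i\subseteq\Delta_0$ be the union of the paths of $\cB_i$. By a second application of Ramsey's theorem, we may assume that the map $U_i\to\Delta_j$ is surjective either for no pair $j<i$, or for all such pairs.

\paragraph{Case 1: it is never surjective.}
The core of $U_i$ is a union of topological edges of $\Delta_0$. So, after passing to a subsequence which keeps $\Delta_0$, it is a subgraph $A$ independent of $i$. Let $A_j$ be the image of $A$ in $\Delta_j$. This is a proper core subgraph, so $\kappa(A_j)\le c-1$.

The graph $U_i$ has at most $4s$ vertices of valence one, and its vertices of valence at least three are among those of $\Delta_0$. So it is obtained from $A$ by adding a forest made of boundedly many arcs. A reduced path in $U_i$ which leaves $A$ never returns to it. Hence we can subdivide the bands of $\cB_i$ into boundedly many bands, each of whose paths lies in $A$ or in one arc. By Lemma \ref{Eliminate}, the relation induced on $A$ is generated by a set $\cB_i'$ of boundedly many bands on $A$.

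The graphs $A_j$ and the sets $\cB'_i$ inherit (a) and (c). They also satisfy (b): if $A_j$ absorbed $\cB'_i$, then $\Delta_j$ would absorb $\cB_i$ by Lemma \ref{Peel}. This contradicts the induction hypothesis.

\paragraph{Case 2: it is always surjective.}
Let $E$ be a longest topological edge of $\Delta_0$, so that $|E|\ge|\Delta_0|/2c$. It is covered by the at most $2s$ paths of $\cB_i$. Each of these either traverses $E$ or meets it in at most two intervals. So one of them has a subpath in $E$ of length at least $|E|/4s$.

Mark off along $E$ consecutive segments of length $\max(1,\lfloor|E|/16s\rfloor)$. There are at most $32s$ of them, each has length at least $|E|/32s$, and the subpath just found contains one. After passing to a subsequence which keeps $\Delta_0$, it contains the same segment $p$ for every $i$.

Let $W$ be the label of $p$, and let $p_i$ be the path which the band matches with $p$. Then $|W|\ge|\Delta_0|/64sc$. By (a) and (\ref{New}), and since the graphs are folded,
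\begin{equation}\label{Meet}
\text{$p_i$ and $p$ have the same image in $\Delta_j$ if and only if $j\ge i$.}
\end{equation}
In particular, the paths $p_i$ are distinct.

Lemma \ref{Periodic} partitions the paths labelled $W$ into boundedly many classes. After passing to a further subsequence, we may assume that all the $p_i$ lie in one class. At some common time they are then at vertices $x_i=v\cdot z^{l_i}$. By (\ref{Meet}), for $j\ge1$ the vertices $x_i$ and $x_1$ have the same image in $\Delta_j$ exactly when $j\ge i$.

Since $x_1$ and $x_2$ are identified in $\Delta_2$, the images of all the $x_i$ lie on one $z$-cycle of $\Delta_2$. For $j\ge2$, let $k_j$ be the length of the image of this cycle in $\Delta_j$. Then $k_{j+1}$ divides $k_j$. Moreover $k_{j+1}\ne k_j$, because $x_{j+1}$ and $x_1$ are identified in $\Delta_{j+1}$ but not in $\Delta_j$. Thus $k_2\ge2^{m-2}$ for every $m$, which contradicts (c).
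\end{proof}

\subsection{Proof of Theorem \ref{Finiteness}}

We may assume $K\ne1$. Call a morphism $b:B\to H$ admissible if it is isolated and $b(y)$ lies in $K$.

\paragraph{A chain of constant rank.}
For a finitely generated $Y\le H$, let $\delta(Y)$ be the least rank of a finitely generated subgroup of $H$ containing $Y$. If $b$ is admissible, then $\langle K,b(B)\rangle$ is an algebraic extension of $K$ of bounded rank. Consider the subgroups $Y$ generated by $K$ and the images of finitely many admissible morphisms. By Proposition \ref{Uniform}, $\delta(Y)$ is bounded in terms of $B$ and $\rk K$. Choose such a subgroup $Y_0$ for which $\delta=\delta(Y_0)$ is maximal.

Suppose that no subgroup of rank $\delta$ contains the images of all admissible morphisms. We build a chain $Z_0\le Z_1\le\cdots$ of subgroups of rank $\delta$ containing $Y_0$, and admissible morphisms $b_i$, such that
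$$b_i(B)\le Z_i\qquad\text{and}\qquad b_i(B)\not\le Z_{i-1}.$$
Let $Z_0$ be any subgroup of rank $\delta$ containing $Y_0$. Given $Z_{i-1}$, choose $b_i$ whose image it does not contain. By maximality of $\delta$, some subgroup $Z'$ of rank $\delta$ contains $Y_0$ and $b_i(B)$.

Work in the free group $F=\langle Z_{i-1},Z'\rangle$. By Lemma \ref{Closure}, $\dim V(Y_0)=\rk\cl(Y_0)\ge\delta$. The spaces $V(Z_{i-1})$ and $V(Z')$ contain $V(Y_0)$ and have dimension at most $\delta$, so all three are equal. We can therefore take $Z_i=\cl(Y_0)$.

\paragraph{The associated configuration.}
For each $n$, choose a basis of $Z_n$ in which some non trivial element of $Z_0$ is cyclically reduced. For $j\le n$, let $\Delta_j$ be the Stallings graph of $Z_j$ with respect to this basis. These are folded core graphs of complexity $2\delta-1$. Condition (c) holds by Lemma \ref{Roots}.

Fix a finite presentation of $B$ whose generators include $y$ and whose relators have length three. Given $i\le n$, represent each generator $g$ by a reduced loop labelled $b_i(g)$. For the generators in $y$, take this loop in $\Delta_0$. For the others, attach a new loop at the base vertex. Call the resulting graph $\Delta_0^+$.

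Each relator gives three reduced words of the form $\alpha\beta^{-1}$, $\beta\gamma^{-1}$, $\gamma\alpha^{-1}$. Matching the two occurrences of each of $\alpha,\beta,\gamma$ gives at most three bands on $\Delta_0^+$. Let $\Theta$ be the quotient of $\Delta_0^+$ by all these bands. The relators become null homotopic in $\Theta$, so $b_i$ factors through $\pi_1(\Theta)$.

By Lemma \ref{Eliminate}, the relation induced on the edges of $\Delta_0$ is generated by a set $\cB_i$ of bands on $\Delta_0$, whose size is bounded in terms of the presentation.

Since $b_i(B)\le Z_i$, the map $\Delta_0\to\Delta_i$ extends to $\Delta_0^+$. The two paths of each band on $\Delta_0^+$ start at the base vertex, so they have the same image in the folded graph $\Delta_i$. This proves (a).

Finally, suppose that $\Delta_j$ absorbs $\cB_i$ for some $j<i$. By Lemma \ref{Peel} it absorbs the map $\Delta_0\to\Theta$. By (\ref{Lift}), $b_i$ lifts to a morphism $B\to Z_j*\Phi$ which sends $y$ into $Z_j$. By Kurosh's theorem, its image $P$ has the form $(P\cap Z_j)*\Phi'$ with $\Phi'$ free. The factor $P\cap Z_j$ maps injectively to $H$. Since $b_i$ is isolated, $\Phi'$ is trivial. Thus $b_i(B)\le Z_j\le Z_{i-1}$, which is false. This proves (b).

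We have built a configuration, contradicting Proposition \ref{NoConfiguration}. \qed

\section{Proving elementarity}\label{Elementarity}

Let $H$ be locally free with cyclic centralizers. Given a formula, take the finite family and the integer $m$ provided by Proposition \ref{Witness}. Applying Theorem \ref{Finiteness} repeatedly, we see that if $K\le H$ is finitely generated, then $K^{(m)}$ lies in a subgroup whose rank is bounded in terms of the formula and of $\rk K$. Since being isolated does not depend on the ambient group, the group $K^{(m)}$ computed in a subgroup $L\ge K$ is contained in the one computed in $H$.

\begin{proof}[Proof of Theorem \ref{Local}]
After adding two generators to $K$, we may assume that it is non abelian. We argue by induction on $\phi$. For atomic formulas take $K'=K$. Negation changes nothing, and for a conjunction take the subgroup generated by the two subgroups already obtained.

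Let $\phi(y)=\exists x\,\psi(x,y)$. Choose a subgroup $K_1$ of bounded rank containing the group $K^{(m)}$ associated to $\psi$. Let $K'$ be given by the induction hypothesis for $\psi$ and $K_1$. Fix a tuple $y$ in $K$ and a finitely generated $L$ with $K'\le L\le H$.

Suppose $L\models\phi(y)$. By Proposition \ref{Witness}, there is $x$ in $K_1$ with $L\models\psi(x,y)$. By the choice of $K'$, we get $H\models\psi(x,y)$.

Conversely, suppose $H\models\psi(x_0,y)$. By the induction hypothesis for $\psi$ and $\langle K,x_0\rangle$, there is a finitely generated $L_0$ with $K'\le L_0\le H$ and $L_0\models\psi(x_0,y)$. By Proposition \ref{Witness}, there is $x$ in $K_1$ with $L_0\models\psi(x,y)$. Using the choice of $K'$ twice, we get first $H\models\psi(x,y)$, and then $L\models\psi(x,y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $\phi$ be a sentence. By Theorem \ref{Local}, it has the same truth value in $H$ as in some non abelian finitely generated subgroup of $H$. This subgroup is free, and all non abelian free groups have the same theory \cite{Sel6,KM06}.
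\end{proof}

\begin{proof}[Proof of Theorem \ref{Embedding}]
We apply the Tarski--Vaught test. Let $y$ be a tuple in $H$, and suppose $H'\models\psi(x_0,y)$. Choose a non abelian finitely generated $K\le H$ containing $y$, and compute in $H'$ the group $K^{(m)}$ associated to $\psi$. Images of isolated morphisms are algebraic extensions, so $K^{(m)}\le H$. Also, $K^{(m)}$ lies in a finitely generated subgroup $K_1$ of $H'$.

By Theorem \ref{Local}, some finitely generated $L\le H'$ contains $\langle K_1,x_0\rangle$ and agrees with $H'$ on $\psi$ for all tuples in this subgroup. In particular $L\models\psi(x_0,y)$. By Proposition \ref{Witness}, there is $x$ in $K^{(m)}$ with $L\models\psi(x,y)$. Then $x$ lies in $H$ and $H'\models\psi(x,y)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BD} G. Bergman and W. Dicks, Universal derivations and universal ring constructions, Pacific J. Math. 79 (1978).
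\bibitem{BS} A. Byron and R. Sklinos, Fields definable in the free group, Trans. Amer. Math. Soc. Ser. B 6 (2019).
\bibitem{Coh} P. M. Cohn, Free rings and their relations, 2nd ed., Academic Press, 1985.
\bibitem{FW} N. Fine and H. Wilf, Uniqueness theorems for periodic functions, Proc. Amer. Math. Soc. 16 (1965).
\bibitem{FZ} H. Fischer and A. Zastrow, The fundamental groups of subsets of closed surfaces inject into their first shape groups, Algebr. Geom. Topol. 5 (2005).
\bibitem{GLS} V. Guirardel, G. Levitt and R. Sklinos, Towers and the first-order theory of hyperbolic groups, arXiv:2007.14148.
\bibitem{JZ} A. Jaikin-Zapirain, Free groups are $L^2$-subgroup rigid, preprint, 2024.
\bibitem{KM05} O. Kharlampovich and A. Myasnikov, Implicit function theorem over free groups, J. Algebra 290 (2005).
\bibitem{KM06} O. Kharlampovich and A. Myasnikov, Elementary theory of free non-abelian groups, J. Algebra 302 (2006).
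\bibitem{KN} O. Kharlampovich and C. Natoli, Countable elementary free groups, arXiv preprint.
\bibitem{Lew} J. Lewin, Fields of fractions for group algebras of free groups, Trans. Amer. Math. Soc. 192 (1974).
\bibitem{Mak} G. S. Makanin, Equations in a free group, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982).
\bibitem{MVW} A. Miasnikov, E. Ventura and P. Weil, Algebraic extensions in free groups, in Geometric group theory, Birkh\"auser, 2007.
\bibitem{PS16} C. Perin and R. Sklinos, Forking and JSJ decompositions in the free group, J. Eur. Math. Soc. 18 (2016).
\bibitem{PS18} C. Perin and R. Sklinos, Forking and JSJ decompositions in the free group II, arXiv preprint, 2018.
\bibitem{Sel1} Z. Sela, Diophantine geometry over groups I: Makanin--Razborov diagrams, Publ. Math. IH\'ES 93 (2001).
\bibitem{Sel2} Z. Sela, Diophantine geometry over groups II: Completions, closures and formal solutions, Israel J. Math. 134 (2003).
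\bibitem{Sel5} Z. Sela, Diophantine geometry over groups V$_1$: Quantifier elimination I, Israel J. Math. 150 (2005).
\bibitem{Sel6} Z. Sela, Diophantine geometry over groups VI: The elementary theory of a free group, Geom. Funct. Anal. 16 (2006).
\bibitem{Sel8} Z. Sela, Diophantine geometry over groups VIII: Stability, Ann. of Math. 177 (2013).
\bibitem{Sel9} Z. Sela, Diophantine geometry over groups IX: Envelopes and imaginaries, arXiv:0909.0774 (numbering of the latest version).
\bibitem{Sel10} Z. Sela, Diophantine geometry over groups X: The elementary theory of free products of groups, arXiv:1012.0044.
\bibitem{She} A. Shenitzer, Decomposition of a group with a single defining relation into a free product, Proc. Amer. Math. Soc. 6 (1955).
\bibitem{Sta} J. Stallings, Topology of finite graphs, Invent. Math. 71 (1983).
\bibitem{Tak} M. Takahasi, Note on chain conditions in free groups, Osaka Math. J. 3 (1951).
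\end{thebibliography}

\end{document}
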